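\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,theorem}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}\newtheorem{rem}[thm]{Remark}}
\newtheorem{thmi}{Theorem}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\heading}[1]{\begin{center}\textit{#1}\end{center}}

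\begin{document}

\title{Shafarevich morphisms and homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

The fundamental group of a compact K\"ahler manifold gives rise to holomorphic fibrations, and some of these can be recognized by topology alone. The first example is the Albanese map: F.~Catanese showed that the dimension of its image is a homotopy invariant \cite{cat}. A non-abelian example is the theorem of Y.-T.~Siu that the fundamental group detects fibrations over curves of genus at least two \cite{siu}. The general construction is due to F.~Campana and J.~Koll\'ar \cite{cam,ko}. They attach to $X$ a meromorphic fibration which contracts, through a very general point, exactly the subvarieties whose fundamental group has finite image in $\pi_1(X)$. The dimension of its base is the \emph{$\Gamma$-dimension} $\gamma d(X)$, and $\pi_1(X)$ is called \emph{big} if $\gamma d(X)=\dim X$.

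How far this fibration is governed by topology has been asked since its introduction (\cite{ka}, \cite[\S18.4]{ko}), mostly in the weaker form of its behavior in families. For surfaces $\gamma d(X)$ depends only on $\pi_1(X)$, but from dimension three on it is not determined by $\pi_1(X)$ and $\dim X$ \cite{cl}. We prove that it is a homotopy invariant whenever $\pi_1(X)$ is linear over $\Z$. For an arbitrary projective manifold we prove the same for the part of the fibration that is seen by integral local systems.

To state the result, call a subgroup of $\pi_1(X)$ \emph{small} if it has finite image under every representation $\pi_1(X)\to\GL_N(\Z)$. We consider manifolds of one of the following two kinds.
\begin{itemize}
\item[(A)] Smooth complex projective varieties, with arbitrary fundamental group.
\item[(B)] Compact K\"ahler manifolds whose fundamental group embeds in some $\GL_N(\Z)$.
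\end{itemize}
In both cases there is a morphism $s_X:X\to\Sh_\Z(X)$ with connected fibers, which contracts exactly the connected subvarieties whose fundamental group has small image (see \S\ref{ss-sh}). If $\pi_1(X)$ embeds in $\GL_N(\Z)$, then $s_X$ is the usual Shafarevich morphism and $\dim\Sh_\Z(X)=\gamma d(X)$.

\begin{thmi}\label{ti1}
Let $X$ and $Y$ be both of kind {\rm (A)} or both of kind {\rm (B)}. If there is a continuous map $f:X\to Y$ inducing an isomorphism of fundamental groups, then
\[
\dim\Sh_\Z(X)\le\dim\Sh_\Z(Y).
\]
In particular $\dim\Sh_\Z$ is a homotopy invariant of smooth projective varieties. Among compact K\"ahler manifolds with fundamental group linear over $\Z$, the $\Gamma$-dimension and the bigness of the fundamental group are homotopy invariants.
\end{thmi}

\heading{The perverse filtration}

Theorem \ref{ti1} is the degree zero part of a statement about all of cohomology. For a local system $L$ on $X$, let $P_\bullet H^*(X,L)$ be the perverse Leray filtration of $s_X$. Its definition uses the complex structure of $X$, but it is respected by continuous maps.

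\begin{thmi}[Theorem \ref{tmain}]\label{ti2}
For $f$ as in Theorem \ref{ti1}, every local system $L$ on $Y$ and every $i$, one has
\[
f^*P_iH^*(Y,L)\subset P_iH^*(X,f^*L).
\]
\end{thmi}

For instance, a homotopy equivalence matches the cohomology classes which vanish on the general fibers of $s_X$ and $s_Y$.

\heading{Period maps}

For variations of Hodge structure no condition on the map is needed.

\begin{thmi}[Theorem \ref{tperiod}]\label{ti3}
Let $f:X\to Y$ be a continuous map of compact K\"ahler manifolds and $\mathbb V$ a $\Z$-local system on $Y$. Suppose that $\mathbb V$ and $f^*\mathbb V$ both underlie polarized variations of Hodge structure. Then the period image of $X$ has dimension at most that of $Y$.
\end{thmi}

We assume no relation between the Hodge bundles of the two variations, or even between their Hodge numbers.

\heading{A vanishing theorem for pairs}

Suppose that two varieties $S_1$ and $S_2$ carry coverings with the same group $\Gamma$, and put $W=(\widetilde S_1\times\widetilde S_2)/\Gamma$. The graph of a continuous map $S_1\to S_2$ compatible with the coverings lifts to a non-trivial cycle of dimension $2\dim S_1$ in $W$. Under a positivity assumption we show that $W$ has no homology above its complex dimension $\dim S_1+\dim S_2$, which forces $\dim S_1\le\dim S_2$. The space $W$ is usually not Stein, since for $S_1=S_2$ it contains the diagonal. We use instead Morse theory for a function which measures the distance between pluriharmonic maps defined on the two factors. The bound on its index requires these maps to degenerate only in complex directions, and we achieve this with the circle action of non-abelian Hodge theory.

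\heading{Organization of the paper}

Section 1 collects the results we use on harmonic bundles, Shafarevich morphisms and perverse filtrations. Section 2 proves the vanishing theorem. Section 3 constructs representations to which it applies, and Section 4 deduces the theorems above.

\heading{Related and future works}

Apart from the theorems of Catanese and Siu, the closest results known to us concern the conjecture of Campana and Claudon that $\gamma d$ is constant in K\"ahler families. B.~Claudon proved it for surfaces and for threefolds not of general type \cite{cl}. Y.~Deng, C.~Mese and B.~Wang proved it when $\pi_1$ has an almost faithful representation which is reductive, rigid and integral. They also proved that $\gamma d$ is lower semicontinuous in projective families with linear $\pi_1$ \cite{dmw}. Their arguments follow harmonic maps along the family. Theorem \ref{ti1} needs no family, and neither rigidity nor reductivity.

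Our Morse theory descends from the proof of the Lefschetz theorem by Andreotti and Frankel \cite{af}. A version of that proof for two submanifolds, in positive curvature, is in \cite{sw}. Vanishing for one perverse sheaf on a Stein covering is studied in \cite{lmw}. The circle action on local systems is C.~Simpson's \cite{s}, and we use its extension to differential forms with coefficients in all semisimple local systems, as in \cite[\S2.4]{kpt}. The use of twisted one-forms to account for unipotent monodromy goes back to \cite{ekpr}.

We do not settle the homotopy invariance of $\gamma d$ for arbitrary fundamental groups, or for all subgroups of $\GL_N(\C)$. Non-integral representations bring in harmonic maps to buildings, for which we have no substitute for the circle action.

\heading{Notations and conventions}

The letters $X,Y,Z$ denote connected compact K\"ahler manifolds, and $J$ denotes the complex structure on real tangent vectors. A \emph{space} is a reduced compact complex space which is a holomorphic image of such a manifold. Its irreducible closed subspaces have K\"ahler resolutions \cite{va}, and all resolutions are taken K\"ahler. Sheaves have complex coefficients, and local systems have finite rank unless we say otherwise. A \emph{$\Gamma$-covering} is a principal $\Gamma$-bundle, not necessarily connected, with $\Gamma$ finitely generated. Two semipositive forms are \emph{equivalent} if each is bounded by a constant multiple of the other.

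\section{Review of harmonic bundles and Shafarevich morphisms}

This section fixes terminology and states the results from the literature on which the proofs depend.

\subsection{Harmonic pairs}\label{ss-harm}

Let $\fa$ be an affine action of $\Gamma$ on a finite dimensional complex vector space $V$, and let $\widetilde Z\to Z$ be a $\Gamma$-covering. Suppose that the linear part of $\fa$ defines a semisimple flat bundle $(V,D)$ on $Z$. We use the following facts from \cite{co} and \cite[\S\S1--2]{s}. The bundle has a pluriharmonic metric $h$, and
\[
D=\partial+\db+\theta+\theta^*,\qquad D'=\partial+\theta^*,\qquad D''=\db+\theta,
\]
where $\nabla=\partial+\db$ is unitary and $\nabla\theta=0$. These operators do not depend on the choice of $h$. The operators $D'$ and $D''$ are anticommuting differentials with the same harmonic forms as $D$. A one-form is harmonic if and only if it is killed by both. A $D''$-closed and $D'$-exact form is $D'D''$-exact.

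By Hodge theory there is an $\fa$-equivariant map $\sigma:\widetilde Z\to V$ such that $\eta=d\sigma$ is harmonic. We call $(h,\sigma)$ a \emph{harmonic pair}. Semisimplicity and harmonic pairs are preserved by holomorphic pull-back. If $\alpha$ and $\beta$ are the parts of $\eta$ of type $(1,0)$ and $(0,1)$, harmonicity means
\begin{equation}\label{e-harm}
\partial\alpha=\theta\wedge\alpha=\db\beta=\theta^*\wedge\beta=0,\qquad
\db\alpha+\theta\wedge\beta=\partial\beta+\theta^*\wedge\alpha=0.
\end{equation}
View $h$ as a map from $\widetilde Z$ to positive Hermitian matrices, so that $h^{-1}dh=-2(\theta+\theta^*)$. On every holomorphic disc with coordinate $x+iy$ one has the harmonic map equations
\begin{equation}\label{e-disc}
(h^{-1}h_x)_x+(h^{-1}h_y)_y=0,\qquad (h\sigma_x)_x+(h\sigma_y)_y=0.
\end{equation}

We attach to the pair two semipositive quadratic forms on the real tangent bundle of $Z$:
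\[
g(v)=|h^{-1}dh(v)|_h^2+|d\sigma(v)|_h^2,\qquad
\ell(v)=|\theta(v)|_h^2+|\alpha(v)|_h^2+|\beta(v)|_h^2 .
\]
Up to equivalence they depend only on $\fa$ and the covering. The form $\ell$ is Hermitian and is equivalent to $g(v)+g(Jv)$. Its $(1,1)$-form
\[
\omega=i\tr(\theta\wedge\theta^*)+ih(\alpha,\alpha)-ih(\beta,\beta)
\]
is closed. Indeed $\nabla\theta=0$, and by \eqref{e-harm} both $h(\alpha,\alpha)$ and $h(\beta,\beta)$ have differential $h(\beta,\theta^*\wedge\alpha)+h(\alpha,\theta\wedge\beta)$.

\begin{df}\label{dpos}
The action $\fa$ is \emph{balanced} on $Z$ if its linear part is semisimple on $Z$ and $g$ is equivalent to $\ell$. A space $S$ with a $\Gamma$-covering is \emph{$\fa$-positive} if every irreducible closed subspace of $S$ has a resolution on which $\fa$ is balanced and $\omega$ is positive definite at some point.
\end{df}

For $\lambda\in U(1)$ the connection $\nabla+\lambda\theta+\overline\lambda\theta^*$ is flat, with the same pluriharmonic metric. By \eqref{e-harm}, the form $\lambda\alpha+\beta$ is harmonic for it (compare \cite[\S2.4]{kpt}). This connection and this form define an affine action $\fa_\lambda$ of $\pi_1(Z)$, which we call a \emph{rotation} of $\fa$. Rotation preserves irreducibility, the dimensions of $H^0$ and $H^1$, and the form $\ell$. Expanding the squares gives
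\begin{equation}\label{e-average}
\sum_{\lambda^4=1}g_{\fa_\lambda}(v)=32|\theta(v)|^2+4|\alpha(v)|^2+4|\beta(v)|^2 .
\end{equation}
When $Z$ is projective, rotation is a continuous action of $U(1)$ on the space of isomorphism classes of irreducible representations of given rank \cite[Proposition 1.5]{s}.

\subsection{Shafarevich morphisms}\label{ss-sh}

\begin{thm}\label{tsh}
Let $\rho:\pi_1(X)\to\GL_N(\C)$ be a representation. Suppose that $X$ is projective or that $\rho$ is faithful. Then there is a holomorphic surjection $s_\rho$ from $X$ to a normal space, with connected fibers, such that:
\begin{enumerate}
\item $\rho$ has finite image on the fundamental group of every fiber;
\item if $Z\to X$ is holomorphic and $\rho(\pi_1(Z))$ is finite, then $Z$ maps into a fiber.
\end{enumerate}
\end{thm}

The projective case is \cite[Theorem 1.3]{bbt}, after passing to the coarse space. The faithful case follows from the holomorphic convexity of the universal covering (\cite{ekpr}, \cite[Th\'eor\`eme 3]{cce}).

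The fibers of $s_{\rho\oplus\rho'}$ are contained in those of $s_\rho$. So in case (A), by the descending chain condition in $X\times X$, there is an integral representation $\rho$ whose fibers are not refined by adding any other integral representation. In case (B) take $\rho$ integral and faithful. We define $s_X:X\to\Sh_\Z(X)$ to be $s_\rho$. The fundamental groups of its fibers have small image, and it contracts every $Z\to X$ for which $\pi_1(Z)$ has small image.

\subsection{The perverse filtration}

A bounded constructible complex $\cK$ on a space lies in ${}^pD^{\le i}$ if $\dim\operatorname{Supp}\mathcal H^m(\cK)\le i-m$ for all $m$ \cite{bbd}. Let $s:X\to S$ be a holomorphic surjection with connected fibers, and put $n=\dim X$ and $k=\dim S$. For a local system $L$ on $X$ one sets
\[
P_iH^m(X,L)=\operatorname{Im}\bigl(H^m(S,{}^p\tau_{\le i}Rs_*L)\to H^m(X,L)\bigr).
\]

\begin{lem}\label{lperv}
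\begin{enumerate}
\item Under Poincar\'e duality, $P_iH^m(X,L)$ is the annihilator of $P_{2n-1-i}H^{2n-m}(X,L^\vee)$.
\item $P_{m+k}H^m(X,L)=H^m(X,L)$, and $P_{m+k-1}H^m(X,L)$ is the kernel of the restriction to a general fiber.
\item Let $X'\to X$ be a connected finite \'etale covering, and filter the cohomology of $X'$ using the Stein factorization of $X'\to S$. A class on $X$ lies in $P_i$ if and only if its pull-back does.
\end{enumerate}
\end{lem}
\pf The subspace $P_i$ is the kernel of the map to $H^m(S,{}^p\tau_{\ge i+1}Rs_*L)$. Verdier duality exchanges the truncations and sends $Rs_*L$ to $Rs_*L^\vee[2n]$, which gives (1).

The complex ${}^p\tau_{\ge i}Rs_*L$ has cohomology sheaves in degrees at least $i-k$. By the cosupport condition, its sheaf in degree $i-k$ has no non-zero section with nowhere dense support. The general stalk of this sheaf is $H^{i-k}$ of the fiber. Taking $i=m+k+1$ and $i=m+k$ gives (2).

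Part (3) holds because finite direct images are $t$-exact and $L$ is a direct summand of the direct image of its pull-back. \epf

\section{The vanishing theorem}

Throughout this section $\fa$ is a fixed affine action of $\Gamma$ on $V$. For two spaces with $\Gamma$-coverings we put
\[
p:W=(\widetilde S_1\times\widetilde S_2)/\Gamma\longrightarrow S_1\times S_2,\qquad \Lambda=p_*\C .
\]
The map $p$ is a covering, so $\Lambda$ is a local system, in general of infinite rank. We first bound the index of certain quadratic forms. We then construct a function on $W$ whose Hessian is of this kind, and apply Morse theory to one pair of strata at a time.

\subsection{A lemma on quadratic forms}

Let $T_1,T_2$ be Hermitian vector spaces of complex dimensions $d_1,d_2$, and put $d=d_1+d_2$. A real quadratic form on $T_1\oplus T_2$ is \emph{negligible} if it equals $R_1(v_1)+R_2(v_2)$ with $R_i(Jv)=-R_i(v)$. We write $Q\equiv Q'$ if $Q-Q'$ is negligible, and $Q\succeq Q'$ if $Q-Q'$ is the sum of a negligible form and a semipositive one.

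\begin{lem}\label{lquad}
Given $d$ and $C\ge1$, there is $\delta>0$ with the following property. Let $A_1,A_2$ be real linear maps from $T_1,T_2$ to a Euclidean space, with $|A_iJv|\le C|A_iv|$. Suppose that for some $\mu>0$
\[
Q\succeq|A_1v_1-A_2v_2|^2-2\delta\bigl(|A_1v_1|^2+|A_2v_2|^2\bigr)+\mu\bigl(|v_1|^2+|v_2|^2\bigr).
\]
Then $Q$ is positive definite on a subspace of real dimension $d$.
\end{lem}
\pf Put $\kappa=1/(4+4C^2)$ and $\delta=\kappa^d/25$. Define norms by $N_i(v)^2=|A_iv|^2+\mu|v|^2$, and abbreviate $N_i=N_i(v_i)$. The triangle inequality for the vectors $(A_1v_1,\sqrt\mu\, v_1,0)$ and $(A_2v_2,0,\sqrt\mu\, v_2)$ gives
\[
Q\ge R_1(v_1)+R_2(v_2)+(N_1-N_2)^2-2\delta(N_1^2+N_2^2),
\]
with $R_i(Jv)=-R_i(v)$. The Hermitian norm $\|v\|^2=N_i(v)^2+N_i(Jv)^2$ satisfies $N_i(v)^2\le\|v\|^2\le(1+C^2)N_i(v)^2$. Diagonalize $R_i$ with respect to it. The operator $J$ exchanges the eigenspaces for $t$ and $-t$, so $R_1$ and $R_2$ together have at most $d$ positive eigenvalues. Hence for some $\tau\in\{1,\kappa,\dots,\kappa^d\}$ there is no eigenvalue in $(\kappa\tau,\tau]$.

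Let $T_i^+$ be the sum of the eigenspaces with $t>\tau$, and $T_i^0$ the sum of those with $|t|\le\kappa\tau$. Their real dimensions are $d_i-m_i$ and $2m_i$ for some $m_i$. By symmetry assume $m_1\ge m_2$. The subspace $T_1^+\oplus T_1^0\oplus T_2^+$ has dimension $d+m_1-m_2\ge d$. On it we have $R_1\ge-\tau N_1^2/4$ and $R_2\ge\tau N_2^2$. Since $\tau\le 1$ and $(N_1-N_2)^2+N_2^2\ge(N_1^2+N_2^2)/3$, we obtain there
\[
Q\ge(\tau/12-2\delta)(N_1^2+N_2^2),
\]
and the right hand side is positive definite. \epf

\subsection{The distance between two harmonic pairs}

Let $Z_1,Z_2$ carry $\Gamma$-coverings and harmonic pairs $(h_i,\sigma_i)$ for $\fa$. Give the covering $W$ of $Z_1\times Z_2$ the pull-back of a product K\"ahler metric. The functions
\[
\varphi=\tr(h_1^{-1}h_2)+\tr(h_2^{-1}h_1),\qquad F=|\sigma_1-\sigma_2|_{h_1}^2
\]
are invariant under $\Gamma$, hence are defined on $W$. For a vector $v_i$ tangent to $\widetilde Z_i$ put
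\[
a_i=h_i^{-1}dh_i(v_i),\qquad A_iv_i=(a_i,d\sigma_i(v_i))\in\operatorname{End}(V)\oplus V.
\]
We measure these with $h_1$, for both values of $i$. Where $\varphi\le R$ we have $R^{-1}h_1\le h_2\le Rh_1$, so $|A_iv|^2$ and $g_i(v)$ agree up to a factor $R^2$.

\begin{lem}\label{lhess}
Let $R\ge1$ and $\delta>0$, and put $K=R(1+\delta^{-1})$ and $G=K\varphi+\log(1+F)$. At every point where $\varphi\le R$,
\[
(1+F)\Hess G+\frac{(dF)^2}{1+F}\succeq|A_1v_1-A_2v_2|^2-\delta|A_2v_2|^2 .
\]
\end{lem}
\pf Choose holomorphic normal coordinates on each factor, and let a dot denote differentiation along the line with direction $(v_1,v_2)$. Put
\[
b_i=\dot a_i,\qquad c_i=\ddot\sigma_i+a_i\dot\sigma_i .
\]
These are quadratic in $v_i$, and by \eqref{e-disc} they change sign when $v_i$ is replaced by $Jv_i$. Thus terms which are linear in $b_i$ or $c_i$, with coefficients depending only on the point, are negligible.

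We have $\ddot h_i=h_i(a_i^2+b_i)$, and $a_i$ is self-adjoint for $h_i$. With $H=h_1^{-1}h_2$, and with $\dagger$ denoting the conjugate transpose, this gives
\[
\Hess\tr H\equiv\tr(a_1^2H)-2\tr(a_1Ha_2)+\tr(Ha_2^2)
=\tr\bigl(h_1^{-1}(a_1-a_2)^\dagger h_2(a_1-a_2)\bigr).
\]
The same holds with the indices exchanged. Therefore
\begin{equation}\label{e-phi}
\Hess\varphi\succeq R^{-1}|a_1-a_2|^2 .
\end{equation}
Next put $e=\sigma_1-\sigma_2$. Then $\ddot e=-a_1\dot e+(a_2-a_1)\dot\sigma_2+c_1-c_2$, and so
\begin{align*}
\Hess F&\equiv|a_1e|^2+4\operatorname{Re}\langle a_1e,\dot e\rangle+2|\dot e|^2+2\operatorname{Re}\langle e,\ddot e\rangle\\
&\equiv|a_1e+\dot e|^2+|\dot e|^2+2\operatorname{Re}\langle e,(a_2-a_1)\dot\sigma_2\rangle\\
&\ge|\dot e|^2-\delta|\dot\sigma_2|^2-\delta^{-1}F|a_1-a_2|^2 .
\end{align*}
The left hand side in the lemma equals $K(1+F)\Hess\varphi+\Hess F$. By \eqref{e-phi} and the choice of $K$, it is $\succeq|a_1-a_2|^2+|\dot e|^2-\delta|\dot\sigma_2|^2$. \epf

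\subsection{Morse theory}

Let $B=\bigcup B_j$ be a simple normal crossing divisor in $Z$, possibly empty, with defining sections $t_j$. A function $\psi$ on $Z\setminus B$ is a \emph{potential} for $\omega$ if $\omega+i\partial\db\psi$ extends to a K\"ahler form on $Z$, and $\psi-\sum\nu_j\log|t_j|^2$ extends smoothly to $Z$ for some numbers $\nu_j>0$.

\begin{lem}\label{lpot}
Let $\omega$ be a closed semipositive $(1,1)$-form on $Z$ which is positive definite at some point. After a sequence of blow-ups, $\omega$ has a potential whose divisor $B$ contains the exceptional locus and the preimage of any given proper analytic subset.
\end{lem}
\pf The class of $\omega$ has positive volume. By \cite[Theorem 1.4]{bo}, after blowing up it is the sum of a K\"ahler class and the class of an effective real divisor. Such a decomposition persists under further blow-ups, if we subtract small exceptional divisors from the K\"ahler class. So we may assume that the divisor and the given subsets lie in a simple normal crossing divisor $B$. As the K\"ahler cone is open, we can make all the coefficients along $B$ positive. The Poincar\'e--Lelong formula and the $\partial\db$-lemma then give $\psi$. \epf

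\begin{prop}\label{pmorse}
For $i=1,2$, suppose that $\fa$ is balanced on $Z_i$ and that $\omega_i$ has a potential $\psi_i$ on $U_i=Z_i\setminus B_i$. Put $U=U_1\times U_2$ and $d=\dim U$. Then for every local system $L$ on $U$,
\[
H^j_c(U,L\otimes\Lambda)=0\qquad\text{for }j>d.
\]
\end{prop}
\pf Let $\psi$ be a small positive multiple of $\psi_1+\psi_2$, shifted so that $\psi\le0$. Because $\fa$ is balanced, there are constants $c,C_1>0$ with
\begin{equation}\label{e-psi}
\Hess\psi\succeq c(|v_1|^2+|v_2|^2)-C_1(g_1(v_1)+g_2(v_2)).
\end{equation}
Near the divisor at infinity, $\psi$ is $\sum\nu_j\log|z_j|^2$ plus a smooth function, and we may assume $\sum\nu_j\le1/4$. It follows that, for some $c'>0$ and $T_0$,
\begin{equation}\label{e-grad}
|d\psi|\ge c'e^{-2\psi}\qquad\text{where }\psi\le-T_0 .
\end{equation}
For $T\ge T_0$ let $M_T\subset W$ be the preimage of $\{\psi\ge-T\}$. By \eqref{e-grad}, the gradient flow of $\psi$ identifies $\{\psi\le-T_0\}$ with a collar whose flow lines have bounded length. Hence
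\[
\mathcal N_j=H_j(M_T,\partial M_T;L^\vee)
\]
is independent of $T$, and its dual is $H^j_c(U,L\otimes\Lambda)$.

\smallskip
\emph{Step 1: $\mathcal N_j=0$ for $j>d+1$.} Represent a class by a relative cycle in $M_{T_0}$, and extend it along the collar to a relative cycle $z_T$ in $M_T$. All the $z_T$ lie in one compact subset $\Sigma$ of $W$. Fix a proper smooth function $r\ge0$ on $W$ with bounded gradient and Hessian. Such a function is obtained by smoothing a distance function with a partition of unity lifted from $Z_1\times Z_2$. Put
\[
R_1=\max_\Sigma\varphi,\qquad R_2=2+\max_\Sigma\bigl(\log(1+F)+r\bigr),\qquad R=R_1+R_2 .
\]
Since $\fa$ is balanced, there is $C$ such that $|A_iJv|\le C|A_iv|$ wherever $\varphi\le R$. Take $\delta$ from Lemma \ref{lquad}, then $K$ and $G$ from Lemma \ref{lhess}, and put $b=KR_1+R_2$. On $\Omega=\{G\le b\}$ we have $\varphi\le R$ and $1+F\le e^b$, and therefore $|dG|$ is bounded there. Consider
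\[
\Psi=G+\varepsilon e^\psi+\varepsilon'r ,
\]
where the constants $\varepsilon,\varepsilon'\in(0,1]$ and $T\ge T_0$ are chosen in the following order.
\begin{enumerate}
\item Take $\varepsilon$ with $\varepsilon e^bC_1R^2\le\delta$.
\item Take $T$ so large that $\varepsilon e^\psi|d\psi|>|dG|+|dr|$ on $\Omega\cap\partial M_T$. This is possible by \eqref{e-grad}.
\item Take $\varepsilon'$ with $\varepsilon'\sup|\Hess r|<\varepsilon ce^{-T}$.
\end{enumerate}
The set $M_T\cap\{\Psi\le b\}$ is compact and lies in $\Omega$, and $\Psi\le b-1$ on $z_T$. We have $\Hess e^\psi\ge e^\psi\Hess\psi$. So by \eqref{e-psi}, Lemma \ref{lhess} and the choices (1) and (3), the form
\[
Q=(1+F)\Hess\Psi+\frac{(dF)^2}{1+F}
\]
satisfies the hypothesis of Lemma \ref{lquad} at every point of this set. Restricting to the kernel of $dF$, we see that $\Hess\Psi$ is positive definite on a subspace of dimension at least $d-1$.

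By (2), the descending gradient flow of $\Psi$ leaves $M_T$ transversally along $\Omega\cap\partial M_T$. This property and the Hessian bound survive a $C^2$-small perturbation. We may therefore assume that $\Psi$ is a Morse function on $M'=M_T\cap\{\Psi\le b'\}$, where $b'<b$ is a regular value and $M'$ contains $z_T$. Then $M'$ is obtained, up to homotopy, by attaching cells to its exit set $M'\cap\partial M_T$, one for each critical point. These cells have dimension at most $2d-(d-1)=d+1$. Hence $z_T$ is a relative boundary if $j>d+1$.

\smallskip
\emph{Step 2: $\mathcal N_{d+1}=0$.} The hypotheses also hold for the manifolds $Z_i\times Z_i$, with the product action of $\Gamma\times\Gamma$ on $V\oplus V$ and the sums of the potentials. The corresponding covering is $W\times W$. Write $\mathcal N'_*$ for the groups defined by these data and by $L\boxtimes L$. They may be computed from any exhaustion of $U\times U$ by compact sets with collared complement, for instance from the products $\{\psi\ge-T\}^2$. By the K\"unneth formula, $\mathcal N_{d+1}\otimes\mathcal N_{d+1}$ embeds in $\mathcal N'_{2d+2}$. The latter group vanishes by Step 1. \epf

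\subsection{Perverse sheaves}

\begin{thm}\label{tvan}
Let $S_1,S_2$ be $\fa$-positive spaces, and let $\cK_1\in{}^pD^{\le i_1}(S_1)$ and $\cK_2\in{}^pD^{\le i_2}(S_2)$. Then
\[
H^j\bigl(S_1\times S_2,(\cK_1\boxtimes\cK_2)\otimes\Lambda\bigr)=0\qquad\text{for }j>i_1+i_2 .
\]
\end{thm}
\pf Filtering by cohomology sheaves, we reduce to two constructible sheaves with supports of dimension at most $d_1$ and $d_2$, and must prove vanishing for $j>d_1+d_2$. Consider an irreducible component of the support of either sheaf. By Definition \ref{dpos} and Lemma \ref{lpot}, it has arbitrarily small dense Zariski open subsets of the form $Z\setminus B$, where $\fa$ is balanced on $Z$ and $\omega$ has a potential on $Z\setminus B$. By Noetherian induction, each sheaf is an iterated extension of extensions by zero of local systems on such subsets. For two of these the assertion is Proposition \ref{pmorse}. \epf

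\begin{cor}\label{cfilt}
Let $X\to S_1$ and $Y\to S_2$ be holomorphic surjections with connected fibers onto $\fa$-positive spaces. Let $f:X\to Y$ be a continuous map such that the two $\Gamma$-coverings induced on $X$ are isomorphic. Then $f^*P_iH^*(Y,L)\subset P_iH^*(X,f^*L)$ for all $i$ and $L$.
\end{cor}
\pf Put $n=\dim X$, and take $y\in P_iH^m(Y,L)$ and $x\in P_{2n-1-i}H^{2n-m}(X,f^*L^\vee)$. The class $x\boxtimes y$ comes from $H^{2n}(S_1\times S_2,\cK_1\boxtimes\cK_2)$, with $\cK_1\in{}^pD^{\le2n-1-i}$ and $\cK_2\in{}^pD^{\le i}$. By Theorem \ref{tvan} it is killed by the change of coefficients $\C\to\Lambda$.

The hypothesis says that the pull-back of the covering $W$ to the graph of $f$ has a section. Evaluation on this section is a left inverse to $\C\to\Lambda$ over the graph. So $x\boxtimes y$ itself restricts to zero on the graph, that is, $x\cup f^*y=0$. By Lemma \ref{lperv}(1), $f^*y$ lies in $P_i$. \epf

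\section{Positivity}

Let $X$ be of kind (A) or (B), and put $\pi=\pi_1(X)$. We look for an affine action of $\pi$ which is balanced on $X$ and whose form $\omega$ detects $s_X$. Rotation will make an action balanced, but it destroys integrality. We therefore first enlarge the class of integral representations, in a way which depends only on the group $\pi$.

\subsection{Admissible representations}

Let $\overline\Z$ be the ring of all algebraic integers. Let $M_{N,j}$ be the variety of isomorphism classes of irreducible representations $\rho:\pi\to\GL_N(\C)$ whose space of cocycles $Z^1(\pi,\rho)$ has dimension $j$. It is locally closed in the character variety and is defined over $\Q$.

\begin{df}
In case {\rm (A)}, an irreducible representation is \emph{admissible} if it lies on an irreducible component of some $M_{N,j}$ containing the class of a representation $\pi\to\GL_N(\overline\Z)$. In case {\rm (B)}, every irreducible representation is admissible. An affine action is admissible if its linear part is a direct sum of admissible irreducible representations.
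\end{df}

The irreducible subquotients of an integral representation are admissible. Indeed they are defined over a number field and preserve a lattice, which becomes free over $\overline\Z$.

\begin{lem}\label{lrot}
Rotations of admissible actions are admissible.
\end{lem}
\pf Only case (A) needs proof. The group $U(1)$ acts continuously on $M_{N,j}$. Let $M^\circ$ be the open set of points near which $M_{N,j}$ is a topological manifold. It contains the smooth locus. The variety is locally irreducible along $M^\circ$, because a connected manifold is not disconnected by a closed subset of codimension two. Hence the irreducible components of $M_{N,j}$ are the closures of the connected components of $M^\circ$, and the connected group $U(1)$ preserves each of them. \epf

We use the following form of Rumely's theorem \cite{ru,mb}: if an irreducible closed subvariety of $\mathbb A^m_{\overline\Q}$ has a point with coordinates in $\overline\Z$, then such points are Zariski dense in it.

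\begin{lem}\label{lsmall}
Let $H\subset\pi$ be a small subgroup.
\begin{enumerate}
\item If an irreducible closed subvariety $\mathcal V\subset\Hom(\pi,\GL_N)_{\overline\Q}$ has a $\overline\Z$-point, then every complex point of $\mathcal V$ has finite image on $H$.
\item Every admissible affine action has finite image on $H$.
\end{enumerate}
\end{lem}
\pf By restriction of scalars, every representation over $\overline\Z$ has finite image on $H$. Let $\rho_0$ be the given point, and $H_0=H\cap\ker\rho_0$. Embed $\mathcal V$ in affine space by the matrix entries of a finite set of generators and of their inverses. Rumely's theorem, applied to $\frac13(\mathcal V-\rho_0)$, shows that the $\overline\Z$-points $\rho\equiv\rho_0\bmod 3$ are dense in $\mathcal V$.

For such a point and $\gamma\in H_0$, the matrix $\rho(\gamma)$ has finite order and is congruent to $1$ modulo $3$. If $\zeta$ is one of its eigenvalues, then $(\zeta-1)/3$ is an algebraic integer whose conjugates all have modulus less than $1$. So $\zeta=1$ and $\rho(\gamma)=1$. By density, every point of $\mathcal V$ is trivial on the finite index subgroup $H_0$. This proves (1).

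Part (2) is clear in case (B), where $H$ is finite. In case (A) we may assume that the linear part is irreducible. The pairs $(\rho,c)$ with $\rho$ over a given component of $M_{N,j}$ and $c\in Z^1(\pi,\rho)$ form a vector bundle over a $\mathrm{PGL}_N$-bundle over that component. They therefore form an irreducible subvariety of $\Hom(\pi,\GL_{N+1})$. It contains a $\overline\Z$-point $(\rho_0,0)$, and (1) applies to its closure. \epf

\subsection{Maximal actions}

An admissible action $\fa$ is \emph{maximal on $X$} if for every admissible $\fb$ the form $\ell_\fb$ is bounded by a constant multiple of $\ell_\fa$.

\begin{prop}\label{pmax}
There is an admissible action $\fa_X$ such that, for every admissible $\fb$, the action $\fa_X\oplus\fb$ is maximal and balanced on $X$.
\end{prop}
\pf Let $\fb$ be admissible, with harmonic form $\eta=\alpha+\beta$. The operator $\left(\begin{smallmatrix}D''&\eta\\0&\db\end{smallmatrix}\right)$ makes $V\oplus\C$ a Higgs bundle, with Higgs field $\left(\begin{smallmatrix}\theta&\alpha\\0&0\end{smallmatrix}\right)$. The complex conjugate action gives a second Higgs bundle, in which $\alpha$ is replaced by $\overline\beta$. Let $\mathcal J(\fb)\subset\Omega^1_X$ be the coherent subsheaf generated by the matrix entries of these two Higgs fields in holomorphic frames. Locally $\ell_\fb$ is equivalent to $\sum|\chi_j|^2$, for any generators $\chi_j$ of $\mathcal J(\fb)$.

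We have $\mathcal J(\fb\oplus\fb')=\mathcal J(\fb)+\mathcal J(\fb')$. Increasing sequences of coherent subsheaves of $\Omega^1_X$ are stationary, so some $\mathcal J(\fa)$ contains all the others. By compactness of $X$, this $\fa$ is maximal. Put
\[
\fa_X=\bigoplus_{\lambda^4=1}\fa_\lambda ,
\]
which is admissible by Lemma \ref{lrot}. For $\fa_X\oplus\fb$, the form $g$ is at least $\ell_\fa$ by \eqref{e-average}, and the form $\ell$ is equivalent to $\ell_\fa$ by maximality. Since $g$ is always bounded by a multiple of $\ell$, the proposition follows. \epf

\subsection{The rank of a maximal action}

Let $\fa$ be maximal and balanced on $X$, and let $Z\to X$ be a holomorphic map. Put $e=\dim Z$, and let $q$ be the maximal complex rank of $\omega=\omega_\fa$ on $Z$. By the local description of $\ell$ just given, the rank equals $q$ on a dense Zariski open set $Z^\circ$. Call a vector valued one-form $\chi$ on $Z$ \emph{basic} if it vanishes on $\ker\omega$ over $Z^\circ$, or equivalently if $\omega^q\wedge\chi=0$. In this subsection $\widetilde Z$ is the universal covering.

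\begin{lem}\label{lbasic}
For every $\rho:\pi\to\GL_N(\Z)$ there is a smooth $\rho$-equivariant map $u_\rho$ from $\widetilde Z$ to the space of Hermitian metrics on $\C^N$ whose differential is basic.
\end{lem}
\pf We may assume $q<e$. Filter the flat bundle of $\rho$ on $X$ with irreducible quotients $V_i$, and give these pluriharmonic metrics. A smooth splitting of the filtration writes the connection as $D+\sum_{m\ge1}\xi_m$. Here $D$ is the connection of $\bigoplus V_i$, and $\xi_m$ has values in $\bigoplus_i\Hom(V_{i+m},V_i)$, which is a sum of admissible local systems. Flatness reads
\begin{equation}\label{e-mc}
D\xi_m=-\sum_{0<l<m}\xi_l\wedge\xi_{m-l}.
\end{equation}

As in \cite{gm} and \cite[\S3]{s}, we can choose the splitting so that $D'\xi_m=0$ for all $m$. Indeed, suppose this holds below $m$. By \eqref{e-mc} the form $D'\xi_m$ is $D''$-closed, so it equals $D'D''t=D'Dt$ for some section $t$. A change of splitting replaces $\xi_m$ by $\xi_m-Dt$ and leaves the lower terms alone. With this choice $\xi_m=\eta_m+D'w_m$, where $\eta_m$ is harmonic, and $D\xi_m=D''D'w_m$.

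Now pull back to $Z$. By maximality of $\fa$, the Higgs fields, their adjoints and the forms $\eta_m$ are basic. Suppose that $\xi_l$ is basic for $l<m$. Then $\omega^q\wedge D''D'w_m=0$ by \eqref{e-mc}. Every term of $D''D'w_m-\db\partial w_m$ has a factor $\theta$ or $\theta^*$, so $\omega^q\wedge\db\partial w_m=0$. If $\kappa$ is a K\"ahler form on $Z$, Stokes' formula gives
\[
\int_Z ih(\partial w_m,\partial w_m)\wedge\omega^q\wedge\kappa^{e-q-1}=0 .
\]
The integrand is non-negative, and its vanishing means that $\partial w_m$ is basic. Hence $\xi_m$ is basic.

Let $u_\rho$ be the direct sum of the metrics on the $V_i$, written in a frame which is flat for $D+\xi$, where $\xi=\sum\xi_m$. Then $u_\rho^{-1}du_\rho=-2(\theta+\theta^*)-\xi-\xi^*$, which is basic. \epf

\begin{prop}\label{prank}
One has $q\ge\dim s_X(Z)$.
\end{prop}
\pf Consider the maps $u=(u_{\rho_1},\dots,u_{\rho_t})$ attached to finite families of integral representations. Choose one whose maximal real rank $m$ is as large as possible, and put $\rho=\bigoplus\rho_i$. Then for any integral $\rho'$, the differential of $u_{\rho'}$ vanishes on $\ker du$ wherever $u$ has rank $m$.

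Let $(h,\sigma)$ be the harmonic pair of $\fa$, and put $\Phi=(u,h,\sigma)$. Since $\fa$ is balanced and $du$ is basic, $\ker d\Phi=\ker\omega$ over $Z^\circ$. By density of $Z^\circ$, the map $\Phi$ has real rank at most $2q$ everywhere, and its kernel is a complex subspace wherever the rank is $2q$.

By Sard's theorem in the form of \cite[3.4.3]{fe}, a smooth map sends the set where its rank is less than $m$ to a set of $m$-dimensional Hausdorff measure zero. Applying this to $u$, and likewise to $\Phi$, we find that almost every point $z$ of the open set where $u$ has rank $m$ has the following properties.
\begin{enumerate}
\item The map $u$ has rank $m$ along its whole fiber through $z$.
\item The map $\Phi$ has rank $2q$ along its whole fiber through $z$.
\item The fiber of $Z\to\Sh_\Z(X)$ has dimension $e-\dim s_X(Z)$ at the image of $z$.
\end{enumerate}
Fix such a point. By (1), the connected component $E$ of the fiber of $u$ through $z$ is a submanifold. Let $H$ be its stabilizer in the kernel of $\rho|_{\pi_1(Z)}$. The image of $\rho$ is discrete, so $u$ is proper on $\widetilde Z/\ker\rho$, and $E/H$ is compact.

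Every $u_{\rho'}$ is constant on $E$. Thus $\rho'(H)$ preserves a Hermitian metric and a lattice, and is finite. So $H$ has small image in $\pi$. By Lemma \ref{lsmall}, $\fa$ is trivial on a finite index subgroup $H_0\subset H$, and $\Phi$ descends to the compact manifold $E/H_0$.

By (2), the component through $z$ of the fiber of $\Phi$ in $E/H_0$ is a compact complex manifold of dimension $e-q$, holomorphically immersed in $Z$. Its fundamental group has small image, so it is contracted by $s_X$. By (3), $e-q\le e-\dim s_X(Z)$. \epf

\section{Applications to homotopy types}

We now combine Corollary \ref{cfilt} with the results of Section 3.

\subsection{Invariance of the Shafarevich dimension}

\begin{thm}\label{tmain}
Let $X$ and $Y$ be both of kind {\rm (A)} or both of kind {\rm (B)}, and let $f:X\to Y$ be a continuous map inducing an isomorphism of fundamental groups. Then, for the filtrations defined by $s_X$ and $s_Y$,
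\[
f^*P_iH^*(Y,L)\subset P_iH^*(X,f^*L)
\]
for every $i$ and every local system $L$ on $Y$.
\end{thm}
\pf Identify both fundamental groups with $\pi$ by means of $f$. Admissibility depends only on $\pi$. So by Proposition \ref{pmax}, the action $\fa=\fa_X\oplus\fa_Y$ is maximal and balanced on both $X$ and $Y$. By Selberg's lemma there is a finite index subgroup $\pi'\subset\pi$ such that $\Gamma=\fa(\pi')$ is torsion free. Let $f':X'\to Y'$ be the lift of $f$ to the corresponding coverings. Let $X'\to S_1$ and $Y'\to S_2$ be the Stein factorizations of the maps to $\Sh_\Z(X)$ and $\Sh_\Z(Y)$.

By Lemma \ref{lsmall}, the fundamental group of each fiber has finite, hence trivial, image in $\Gamma$. The two maps are proper with connected fibers, so the $\Gamma$-coverings of $X'$ and $Y'$ descend to $S_1$ and $S_2$.

We claim that $S_1$ is $\fa$-positive. Let $Z$ be a resolution of an irreducible closed subspace of $S_1$, and let $Z'$ be a resolution of a component of $Z\times_{S_1}X'$ which maps onto $Z$. The linear part of $\fa$ is semisimple on $Z'$. It is then semisimple on $Z$, because the image of $\pi_1(Z')$ has finite index in $\pi_1(Z)$. The harmonic pairs of $Z$ and of $X$ pull back to two harmonic pairs on $Z'$, whose forms $g$, and whose forms $\ell$, are equivalent. As $Z'\to Z$ is generically submersive, it follows that $\fa$ is balanced on $Z$. Proposition \ref{prank}, applied to $Z'\to X$, shows that $\omega$ has rank $\dim Z$ at some point of $Z$. This proves the claim, and the same argument applies to $S_2$.

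By Corollary \ref{cfilt}, $f'$ respects the perverse filtrations. By Lemma \ref{lperv}(3), so does $f$. \epf

The next corollary contains Theorem \ref{ti1}.

\begin{cor}\label{cdim}
In the situation of Theorem \ref{tmain}, $\dim\Sh_\Z(X)\le\dim\Sh_\Z(Y)$. If $f$ is a homotopy equivalence, then the dimensions are equal, and $f^*$ identifies the kernels of the restrictions to the general fibers of $s_Y$ and $s_X$.
\end{cor}
\pf By Lemma \ref{lperv}(2), the class $1\in H^0(X,\C)$ lies in $P_i$ exactly when $i\ge\dim\Sh_\Z(X)$, and likewise for $Y$. Since $f^*1=1$, the inequality follows. For a homotopy equivalence, apply the theorem to a homotopy inverse as well, and use Lemma \ref{lperv}(2) in all degrees. \epf

\begin{rem}
In case (A), $\dim\Sh_\Z(X)=\gamma d(X)$ as soon as all small subgroups are finite. By Lemma \ref{lsmall}(1), this holds if $\pi_1(X)$ has a faithful complex representation lying on an irreducible component of $\Hom(\pi_1(X),\GL_N)$ with a $\overline\Z$-point. So $\gamma d$ is also a homotopy invariant of projective manifolds whose fundamental group embeds in $\GL_N(\Z[t_1^{\pm1},\dots,t_m^{\pm1}])$.
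\end{rem}

\begin{rem}
The corollary fails if one uses a single integral representation in place of all of them. Let $\rho:\Z^4\to\Z^2\subset\GL_3(\Z)$ be a projection. Its Shafarevich variety has dimension one on a suitable product of elliptic curves, and dimension two on a simple abelian surface.
\end{rem}

\subsection{Period maps}

\begin{thm}\label{tperiod}
Let $f:X\to Y$ be a continuous map of compact K\"ahler manifolds and $\mathbb V$ a $\Z$-local system on $Y$. Suppose that $\mathbb V$ and $f^*\mathbb V$ underlie polarized variations of Hodge structure. Then $f^*$ respects the perverse filtrations of the Stein factorizations of the two period maps. In particular the period image of $X$ has dimension at most that of $Y$.
\end{thm}
\pf By Selberg's lemma and Lemma \ref{lperv}(3), we may assume that the monodromy group $\Gamma$ of $\mathbb V$ is torsion free. Let $\fa$ be its linear action on a complexified fiber, and let $X\to S_1$ and $Y\to S_2$ be the Stein factorizations. The monodromy groups act freely on the period domains, so the $\Gamma$-coverings descend to $S_1$ and $S_2$.

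Let $Z$ be a resolution of an irreducible closed subspace of $S_1$ or $S_2$. It carries a variation of Hodge structure with generically finite period map. The Hodge metric and $\sigma=0$ form a harmonic pair, and $\theta$ is the differential of the period map. So $\omega$ is positive definite at a general point. The endomorphisms $\theta(v)$ and $\theta(v)^*$ shift the Hodge degree in opposite directions, hence are orthogonal, and $g=8\ell$. Thus $S_1$ and $S_2$ are $\fa$-positive, and Corollary \ref{cfilt} applies. The inequality of dimensions follows as in Corollary \ref{cdim}. \epf

\end{document}
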